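\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\RP}{\R P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\dd}{\mathsf d}
\newcommand{\liea}{\mathfrak a}
\newcommand{\inv}{^{-1}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\bfH}{\mathbf H}
\newcommand{\calD}{\mathcal D}
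\newcommand{\calK}{\mathcal K}
\newcommand{\calO}{\mathcal O}
\newcommand{\calR}{\mathcal R}
\newcommand{\calY}{\mathcal Y}
\newcommand{\calZ}{\mathcal Z}

\title[Boundary actions in class $C^1$]{Boundary actions by lattices in $\SL(n,\R)$: classification in class $C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in $\SL(n,\R)$, $n\ge3$. We show that every action of $\Gamma$ with infinite image by $C^1$ diffeomorphisms of a closed connected $(n-1)$-manifold is topologically conjugate to a projective action on $\RP^{n-1}$ or $S^{n-1}$. This removes the H\"older hypothesis on derivatives from the classification of Brown, Rodriguez Hertz and Wang.

The conjugacy is quasiconformal, is bi-H\"older with every exponent less than one, and is a uniform limit of diffeomorphisms. In particular, the manifold has the standard smooth structure. The conjugacy need not be bi-Lipschitz.
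\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of results}

The Zimmer program asks how much of the rigidity of linear representations of higher-rank lattices survives for their actions on compact manifolds. For lattices in $\SL(n,\R)$, the least dimension of an infinite action was determined by Brown, Fisher and Hurtado. Brown, Damjanovi\'c and Zhang showed that one continuous derivative suffices for this.

\begin{known}[\cite{BFH1,BFH,BDZ}]\label{thm:A}
Let $\Gamma\subset\SL(n,\R)$ be a lattice, $n\ge3$, and let $M$ be a closed manifold. An action $\Gamma\to\Diff^1(M)$ has finite image if $\dim M<n-1$, or if $\dim M=n-1$ and the action preserves a volume form.
\end{known}

In dimension $n-1$ there are infinite actions. By a \emph{projective action} of $\Gamma$ on $Y=\RP^{n-1}$ or $Y=S^{n-1}$ we mean the action on lines, or on rays, of one of the representations
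\[
\gamma\mapsto\varepsilon(\gamma)\,\gamma,\qquad \gamma\mapsto\varepsilon(\gamma)\,{}^t\gamma\inv,
\]
where $\varepsilon\colon\Gamma\to\{\pm1\}$ is a homomorphism. Brown, Rodriguez Hertz and Wang proved that there are no others, provided that derivatives are H\"older continuous.

\begin{known}[{\cite[Theorem 1.1]{BRHW}}]\label{thm:B}
Let $\Gamma$ be as above, let $M$ be closed and connected of dimension $n-1$, and let $r>1$. Every action $\Gamma\to\Diff^r(M)$ with infinite image is $C^r$ conjugate to a projective action.
\end{known}

\subsection{The motivating question}
Theorem~\ref{thm:A} holds in class $C^1$, and it is natural to ask for the classification in the same class. The proof of Theorem~\ref{thm:B} rests on Pesin manifolds, entropy formulas and nonstationary normal forms. These tools are unavailable for $r=1$. For instance, a hyperbolic measure of a $C^1$ diffeomorphism can have trivial stable manifolds \cite{BCS}.

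\subsection{Global classification of $C^1$ actions}
Our main result settles the case $r=1$ for all $n\geq 3$ and all lattices, cocompact or not.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\SL(n,\R)$ be a lattice, $n\ge3$. Let $M$ be a closed connected manifold of dimension $n-1$, and suppose that $\alpha\colon\Gamma\to\Diff^1(M)$ has infinite image. Then there are a projective action $\alpha_0$ on $Y=\RP^{n-1}$ or $Y=S^{n-1}$ and a homeomorphism $\psi\colon M\to Y$ such that
\begin{enumerate}
\item $\psi\circ\alpha(\gamma)=\alpha_0(\gamma)\circ\psi$ for all $\gamma\in\Gamma$;
\item $\psi$ is quasiconformal, and $\psi$ and $\psi\inv$ are $\theta$-H\"older for every $\theta<1$;
\item\label{it:approx} $\psi$ is the uniform limit of $C^\infty$ diffeomorphisms $\psi_j\colon M\to Y$ such that $\psi_j\circ\alpha(\gamma)\circ\psi_j\inv\to\alpha_0(\gamma)$ in the $C^1$ topology for all $\gamma\in\Gamma$.
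\end{enumerate}
\end{theorem}

Thus every $C^1$ action of $\Gamma$ on an exotic $(n-1)$-sphere has finite image. The restriction $\theta<1$ cannot be removed, so Theorem~\ref{thm:B} does not hold verbatim for $r=1$.

\begin{proposition}\label{prop:example}
Every lattice in $\SL(n,\R)$, $n\geq 3$, has a $C^1$ action on $\RP^{n-1}$ which is conjugate to the standard action by a unique homeomorphism, and for which this homeomorphism is not bi-Lipschitz.
\end{proposition}

\begin{remark}
The paper \cite{BRHW} also treats other split groups in the dimension of their smallest flag manifold. We do not prove $C^1$ versions of those results. Our argument uses that $\dim M$ equals the real rank, and the known $C^1$ form of Zimmer's conjecture has a similar restriction \cite{BDZ}.
\end{remark}

\subsection{Related work}
Actions of higher-rank lattices by $C^1$ diffeomorphisms of the circle were treated by Ghys \cite{Gh}. For cocompact lattices, $C^0$-small and Lipschitz-small perturbations of boundary actions are studied in \cite{CINS}. Other recent work assumes more regularity than we do. Rodriguez Hertz and Wang \cite{RHW} treat real-analytic actions in dimension $n$. Lee and Miller \cite{LM} treat sufficiently smooth measure-preserving actions of Kazhdan groups.

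\subsection{Outline of the proof}
As in \cite{BRHW}, we study measures on the suspension that are invariant under the group $P$ of upper triangular matrices. By the invariance principle \cite{AV,BDZ}, such a measure either comes from a $\Gamma$-invariant measure, or is the graph of a measurable finite-valued map from a flag manifold $G/Q$ to $M$. We exclude the first case with property (T), in the spirit of Thurston's stability theorem; compare \cite{LM}. A random walk argument in the style of Le Page then shows that the map is H\"older in $L^1$.

The main difficulty is to show that $G/Q$ is a projective space. We transfer this problem to a compact orbit of the diagonal group, where $C^1$ dynamics is uniform. This needs many compact orbits of small volume, which we obtain from Hecke operators of highly composite level. Hecke operators were used to produce small compact orbits by Solan and Yifrach \cite{SY}. The use of many primes $p$ for which the numbers $p-1$ have a small common multiple goes back to Erd\H os; see \cite{APR}. Differentiable sinks of lattice elements are also central in the work of Gorodnik and Spatzier \cite{GS}.

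Once $Q$ is known, a neutral singular direction and exponential mixing improve the $L^1$ estimate to a uniform one. The example in Proposition~\ref{prop:example} is built by successive conjugations, following Anosov and Katok.

\section{The induced $G$-action and fiberwise dynamics in class $C^1$}

\subsection{Notation}
Put $G=\SL(n,\R)$, $K=\mathrm{SO}(n)$ and $d=n-1$. Let $A=\exp\liea$ be the positive diagonal group, and let $A^+$ consist of its elements with strictly decreasing entries. We evaluate elements of $\liea^*$ on $A$ through the logarithm. Let $P$ and $P^-$ be the upper and lower triangular groups, with unipotent radicals $N$ and $N^-$. Let $W$ be the normalizer of $A$ in $K$, a finite group. Write $|g|$ for the distance from $K$ to $Kg$ in $K\backslash G$. Let $m$ be the Haar probability measure on $\Omega=G/\Gamma$.

Until the appendix, $M$ and $\alpha$ are as in Theorem~\ref{thm:main}, and we write $\gamma x$ for $\alpha(\gamma)(x)$. Fix a smooth Riemannian distance $\dd$ on $M$ of diameter at most $1$. The distance between two finite sets is the Hausdorff distance. Positive constants $c,C$ may change from line to line.

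\subsection{Suspensions and fiberwise metrics}
For a compact metric $\Gamma$-space $X$, let $X^\alpha$ be the quotient of $G\times X$ by $(g,x)\sim(g\gamma,\gamma\inv x)$, with the $G$-action $h[g,x]=[hg,x]$. A probability measure on $X^\alpha$ is \emph{over $m$} if it projects to $m$. These measures form a compact convex set. The $G$-invariant ones correspond to the $\Gamma$-invariant probability measures on $X$.

By \cite{LMR}, word length in $\Gamma$ is at most $C|\gamma|+C$. For a large constant $L_0$, define
\[
\dd_g(x,x')=\max_{\gamma\in\Gamma}e^{-L_0|g\gamma|}\,\dd(\gamma\inv x,\gamma\inv x'),\qquad
\|v\|_g=\max_{\gamma\in\Gamma}e^{-L_0|g\gamma|}\,\|D\gamma\inv v\|.
\]
For $g$ in a compact set, only finitely many $\gamma$ matter, and $\dd_g$ is comparable to $\dd$. For all $g,h\in G$ and $\gamma\in\Gamma$,
\[
\dd_g\le1,\qquad \dd_{hg}\le e^{L_0|h|}\dd_g,\qquad \dd_{g\gamma}(x,x')=\dd_g(\gamma x,\gamma x').
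\]
So the fiberwise derivative $D_yh$ is bounded uniformly in $y\in M^\alpha$. The \emph{exponents} of an $A$-invariant measure are the Lyapunov functionals of this cocycle. By Poincar\'e recurrence, they agree with the exponents for the norms used in \cite{BFH,BDZ}.

Let $\widehat M$ be the blow-up of $M\times M$ along the diagonal. It is the compact $\Gamma$-space formed by the pairs of distinct points and the sphere bundle $SM$. Since $\alpha$ is $C^1$, the formulas
\[
\mathbf c(h,[g,x,x'])=\log\frac{\dd_{hg}(x,x')}{\dd_g(x,x')},\qquad
\mathbf c(h,[g,v])=\log\frac{\|v\|_{hg}}{\|v\|_g}
\]
define a continuous cocycle on $\widehat M^\alpha$. For $y=[g,x]$, let $\ell^\pm_\rho(h,y)$ be the maximum of $\pm\mathbf c(h,\cdot)$ over all pairs and vectors based in the closed $\dd_g$-ball of radius $\rho$ about $x$. These functions are upper semicontinuous and bounded by $L_0|h|$. As $\rho\to0$, they decrease to $\ell_0^\pm(h,y)=\log\|(D_yh)^{\pm1}\|$.

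\subsection{Quoted results}
We use freely Moore's ergodicity theorem, the Mautner phenomenon, and the fact that $m$ is the only $P$-invariant probability measure on $\Omega$. We also use the following results.

\begin{enumerate}[label=(F\arabic*),ref=(F\arabic*),leftmargin=*]
\item\label{F:BFH} Some $A$-invariant measure on $M^\alpha$ over $m$ has a nonzero exponent. Otherwise $\alpha$ has uniform subexponential growth of derivatives \cite[Theorem D]{BFH}. It then has finite image, by \cite[Proposition 5]{BDZ} and the end of the proof of \cite[Theorem 1]{BDZ}.

\item\label{F:AV} Let $a\in A$. An $a$-invariant measure on $M^\alpha$ over $m$ whose fiberwise exponents for $a$ are all nonpositive is invariant under the unstable horospherical subgroup of $a$ \cite[Proposition 4]{BDZ}.

\item\label{F:Oh} In a unitary representation of $G$ without invariant vectors, the matrix coefficient of $g$ between $K$-invariant unit vectors is at most $Ce^{-c|g|}$. In a unitary representation of $\PGL(n,\Q_p)$ without $\SL(n,\Q_p)$-invariant vectors, the coefficient of $\diag(p,1,\dots,1)$ between $\PGL(n,\Z_p)$-invariant unit vectors is at most $p^{-1/4}$ for large $p$ \cite[Theorem 1.1]{Oh}.

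\item\label{F:KM} Let $\kappa>0$ and $R\geq1$. If $f_1,f_2\colon\Omega\to[0,1]$ satisfy $\|f_i\circ h-f_i\|_2\le R\|h-I\|^\kappa$ for $h$ near $I$, then
\[
\Bigl|\int f_1\cdot(f_2\circ g)\,dm-\int f_1\,dm\int f_2\,dm\Bigr|\le CR^2e^{-c|g|},
\]
with $c,C$ depending only on $\kappa$ and $\Gamma$. Also, expanding translates of a box in a horospherical orbit equidistribute in $\Omega$, uniformly for base points in a compact set \cite{KM}.

\item\label{F:RW} Let $\tau$ be a bi-$K$-invariant probability measure on $G$ with continuous compactly supported density. Each $\tau$-stationary probability measure on $X^\alpha$ is the $K$-average of a $P$-invariant one. For measurable $E\subset P^-\backslash G$, the function $g\mapsto\int_K1_E(P^-kg)\,dk$ tends to $0$ or $1$ along almost every path $h_j\cdots h_1g$ of the random walk \cite{Fu1,Fu2}.

\item\label{F:EM} After replacing such a $\tau$ by a convolution power, there is a continuous, proper, integrable function $\Psi\colon\Omega\to[1,\infty)$ such that
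\[
\int\Psi(h\omega)\,d\tau(h)\le\tfrac12\Psi(\omega)+C,
\]
and $|\log\Psi(h\omega)-\log\Psi(\omega)|\le C$ for $h\in\supp\,\tau$ \cite{EM}. Continuity and the last bound can be arranged by convolving with $\tau$. In particular, the walk on $\Omega$ almost surely returns infinitely often to a fixed compact set.
\end{enumerate}

\subsection{Contracting measures}
Call $b\in A$ \emph{contracting} for a measure if all exponents of the measure are negative at $b$.

\begin{lemma}\label{lem:dichotomy}
Let $\mu$ be an $A$-invariant measure on $M^\alpha$ over $m$ with almost everywhere constant exponents. Either $\mu$ is $G$-invariant and its exponents vanish, or $\mu$ is not $G$-invariant and its exponents form a basis of $\liea^*$. In the second case $\mu$ has a regular contracting element.
\end{lemma}

\begin{proof}
There are at most $d=\dim\liea$ exponents. If they do not span $\liea^*$, apply \ref{F:AV} to $a^{\pm1}$, where $a\ne I$ lies in their common kernel. This shows that $\mu$ is $G$-invariant, as in \cite{BDZ}. If $\mu$ is $G$-invariant, then $W$ permutes its exponents. They vanish because nonzero $W$-orbits have at least $n$ elements.
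\end{proof}

\begin{lemma}\label{lem:sinks}
Let $\mu$ be a measure on $M^\alpha$ over $m$, invariant and ergodic under $A$ or under the full diagonal group. Let $b$ be contracting for $\mu$.
\begin{enumerate}
\item There are $k_0\ge1$ and a measurable map $\phi$ from $G$ to the $k_0$-point subsets of $M$, with $\phi(g\gamma)=\gamma\inv\phi(g)$, such that the conditional measure of $\mu$ at $g$ is uniform on $\phi(g)$.
\item\label{it:basin} For almost every $g$, the sets
\[
B(g,x)=\{x'\in M:\dd_{b^tg}(x,x')\to0\text{ as }t\to+\infty\},\qquad x\in\phi(g),
\]
are open, disjoint and independent of the choice of $b$. The convergence is exponential and uniform on compact subsets. For $x'\neq x$, its rate lies between the least and the greatest exponent at $b$. We put $B(g)=\bigcup_xB(g,x)$.
\item\label{it:rec} If $\nu$ is $b$-invariant and over $m$, then $\nu$-almost every $[g,x]$ with $x\in B(g)$ has $x\in\phi(g)$.
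\item\label{it:stable} If $b^tvb^{-t}\to I$, then for almost every $g$ each $B(g,x)$ contains exactly one point of $\phi(vg)$, and $B(vg)=B(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda^-\le\lambda^+<0$ be the extreme exponents at $b$, and let $\epsilon>0$ be small. On each $b$-ergodic component, choose $T$ and then $\rho$ so that $\int\ell^\pm_\rho(b^T,\cdot)<T(\pm\lambda^\pm+\epsilon)$. Let $y=[g,x]$, and suppose that $\dd_{b^jg}(x,x')\le\rho$ for $0\le j<t$. Averaging over the $T$ ways of cutting $[0,t]$ into blocks of length $T$ gives
\begin{equation}\label{eq:blocks}
\pm\mathbf c(b^t,[g,x,x'])\le\frac1T\sum_{j<t}\ell^\pm_\rho(b^T,b^jy)+O(T).
\end{equation}
By Birkhoff's theorem, for almost every $y$ there is $r(y)>0$ such that the $\dd_g$-ball of radius $r(y)$ about $x$ shrinks to $x$ at the stated rates.

This ball has positive conditional measure. By invariance of $\mu$, the conditional measure of the ball of any fixed radius therefore stochastically dominates one fixed positive random variable. So almost every point is an atom of its conditional measure, and ergodicity gives (1).

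By recurrence, $r(b^ty)$ does not tend to $0$. Hence each point of $B(g,x)$ eventually lies well inside one of the shrinking balls. The same holds for the shrinking balls of any other contracting element. This proves \eqref{it:basin}, except for disjointness. Disjointness and \eqref{it:rec} follow from Poincar\'e recurrence for the distances involved.

For \eqref{it:stable}, note that $\dd_{b^tg}(\phi(g),\phi(vg))$ has the same distribution on $\Omega$ as $\dd_g(\phi(g),\phi(b^tvb^{-t}g))$. It therefore tends to $0$ in measure, and so each $B(g,x)$ meets $\phi(vg)$. Finally, $\dd_{b^tvg}$ and $\dd_{b^tg}$ are uniformly comparable for $t\ge0$.
\end{proof}

At a fixed point, we have the following uniform statement.

\begin{lemma}\label{lem:cone}
Let $F$ be a $C^1$ diffeomorphism fixing $z$. In a chart at $z$, let $E^1\oplus\dots\oplus E^l$ be the splitting given by the moduli $e^{\lambda_1}<\dots<e^{\lambda_l}$ of the eigenvalues of $D_zF$. Given $\epsilon>0$, one can choose a norm and a neighborhood $O$ of $z$, and assign an index in $\{1,\dots,l\}$ to each nonzero vector, so that the following hold.
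\begin{enumerate}
\item Vectors of index $1$ make an angle less than $\epsilon$ with $E^1$.
\item For distinct $x,x'\in O$, the index of $Fx-Fx'$ is at least that of $x-x'$. If both equal $i$, then $\log(\|Fx-Fx'\|/\|x-x'\|)$ is within $\epsilon$ of $\lambda_i$.
\item The same holds for $v$ and $D_xF(v)$, for $x\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a norm on $E^i$ for which $D_zF$ multiplies all lengths by nearly $e^{\lambda_i}$. Give a large weight to the norms with $i>1$, and put $\|v\|=\max\|v_i\|$. The index of $v$ is the largest $i$ with $\|v_i\|=\|v\|$. Now use $Fx-Fx'=D_zF(x-x')+o(\|x-x'\|)$ as $x,x'\to z$.
\end{proof}

\section{Main technical theorems and proof of Theorem~\ref{thm:main}}\label{sec:technical}

\begin{theorem}\label{thm:noinv}
The action $\alpha$ preserves no Borel probability measure on $M$.
\end{theorem}

\subsection{The $P$-measure}
Fix a minimal closed invariant set $\Lambda\subset M$ and an ergodic $P$-invariant probability measure $\mu$ on $\Lambda^\alpha$. By the Mautner phenomenon, $\mu$ is ergodic under the diagonal group. Its stabilizer $Q\supset P$ is a parabolic subgroup, and $Q\ne G$ by Theorem~\ref{thm:noinv}.

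By Lemma~\ref{lem:dichotomy}, some chamber $wA^+w\inv$ contains a contracting element. By \ref{F:AV}, $Q\supset wPw\inv$, so $w\in Q$. Hence there is a contracting element $b\in A^+$. Let $\phi$ and $B$ be given by Lemma~\ref{lem:sinks}. After a change on a null set, $\phi$ is a $\Gamma$-equivariant function on a conull subset of $Q\backslash G$. By Lemma~\ref{lem:sinks}\eqref{it:stable}, $B$ is likewise a function on $P^-\backslash G$. We keep this notation in \S\S\ref{sec:lemmas}--\ref{sec:cont}.

\begin{theorem}\label{thm:Q}
The subgroup $Q$ has codimension at most $d$ in $G$.
\end{theorem}

\begin{theorem}\label{thm:cont}
Suppose that $Q$ is the stabilizer of the line $\R e_1$. Then $\Lambda=M$, and there is a $\Gamma$-equivariant covering map $M\to\RP^d$. This map and its local inverses are $\theta$-H\"older for all $\theta<1$.
\end{theorem}

\begin{theorem}\label{thm:linear}
Suppose that $\alpha$ is minimal and that $\psi$ conjugates $\alpha$ to a projective action. If $\psi^{\pm1}$ are $\theta$-H\"older for all $\theta<1$, then $\psi$ is quasiconformal and satisfies conclusion \eqref{it:approx} of Theorem~\ref{thm:main}.
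\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}
By Theorem~\ref{thm:Q}, $Q$ is the stabilizer of a line or of a hyperplane. The two cases are exchanged by the automorphism $g\mapsto w_0\,{}^tg\inv w_0\inv$, where $w_0\in W$ is antidiagonal. So we may assume the first case and apply Theorem~\ref{thm:cont}.

The covering map is a homeomorphism, or it lifts to a homeomorphism onto $S^d$. In the second case $\alpha(\gamma)$ becomes $\pm\gamma$, and the sign is a homomorphism. Theorem~\ref{thm:linear} gives the remaining conclusions. \qed

\section{Absence of invariant measures: proof of Theorem~\ref{thm:noinv}}

Suppose that invariant probability measures exist, and let $\Sigma$ be the closure of the union of their supports. A countable convex combination gives an invariant measure $\nu_0$ with support $\Sigma$.

\subsection{Exponents over $\Sigma$}
Let $\mu'$ be an ergodic $A$-invariant measure on $\Sigma^\alpha$ over $m$. We claim that its exponents vanish. If not, Lemma~\ref{lem:sinks} applies to $\mu'$, and the open sets $B(g,x)$ have positive $\nu_0$-measure. By Lemma~\ref{lem:sinks}\eqref{it:rec}, each $x\in\phi(g)$ is an atom of $\nu_0$. So $\mu'$ has an $A$-invariant density with respect to the $G$-invariant suspension of $\nu_0$. By the Mautner phenomenon, $\mu'$ is $G$-invariant. This contradicts Lemma~\ref{lem:dichotomy} and proves the claim. By \ref{F:BFH}, it follows that $\Sigma\ne M$.

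Fix $a\in A\sm\{I\}$, and put $\ell_\rho=\max(\ell^+_\rho,\ell^-_\rho)\ge0$. Every $a$-invariant measure $\nu$ on $\Sigma^\alpha$ over $m$ satisfies
\begin{equation}\label{eq:zero}
\inf_T\frac1T\int\ell_0(a^T,\cdot)\,d\nu=0.
\end{equation}
Indeed, the left side is upper semicontinuous in $\nu$, and it is unchanged when $\nu$ is averaged over a ball in $A$. Limits of such averages are $A$-invariant, and for them it vanishes by the claim.

\subsection{A slowly decaying matrix coefficient}
Give $M^\alpha$ the measure obtained by integrating the volumes of the norms $\|\cdot\|_g$ against $m$. The unitary representation of $G$ on $L^2(M^\alpha\sm\Sigma^\alpha)$ has no invariant vector, by the definition of $\Sigma$. By \ref{F:Oh}, coefficients of $a^t$ between $K$-invariant unit vectors are $O(e^{-c_0t})$. Fix an integer $R>2d/c_0$, and put $\epsilon=1/(10R)$.

Since $M$ is connected, for each large integer $r$ there is a ball $B_r\subset M\sm\Sigma$ of radius $e^{-r}/2$ which lies within $2e^{-r}$ of a point $z_r\in\Sigma$. Put $t=Rr$. Fix a nonempty bounded open set $\calO=K\calO\subset G$, and a $K$-invariant compact set $\Omega_0\subset\Omega$ with $m(\Omega_0)>3/4$.

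Consider the distribution of $a^j[g,z_r]$, where $g\in\calO$ and $0\le j<t$ are uniformly distributed. Along a subsequence it converges to an $a$-invariant measure $\nu$ on $\Sigma^\alpha$ over $m$. By \eqref{eq:zero}, there are $T$ and $\rho$ with $\int\ell_\rho(a^T,\cdot)\,d\nu<\epsilon T$. By mixing and Markov's inequality, for large $r$ in the subsequence, at least half of the $g\in\calO$ satisfy
\[
a^tg\Gamma\in\Omega_0\qquad\text{and}\qquad\frac1T\sum_{j<t}\ell_\rho(a^T,a^j[g,z_r])\le4\epsilon t<\frac r2.
\]
For these $g$, the estimate \eqref{eq:blocks}, with $a$ in place of $b$, shows inductively that $B_r$ stays within $\rho$ of $z_r$ up to time $t$. The same estimate for tangent vectors shows that the fiberwise Jacobian of $a^t$ on $B_r$ is at least $ce^{-4d\epsilon t}$.

Take the indicator function of the image of $\calO\times B_r$, and that of the part of $M^\alpha\sm\Sigma^\alpha$ over $\Omega_0$. Both are $K$-invariant and have bounded norm. The coefficient of $a^t$ between them is at least $ce^{-dr-2d\epsilon t}\ge ce^{-2dr}$. Since $c_0R>2d$, this is a contradiction for large $r$. \qed

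\section{Technical lemmas on the $P$-measure}\label{sec:lemmas}

\subsection{Basins}

\begin{lemma}\label{lem:basins}\
\begin{enumerate}
\item\label{it:ae} Each $x\in\Lambda$ lies in $B(g)$ for almost every $g$.
\item\label{it:unique} The only $P$-invariant probability measure on $\Lambda^\alpha$ is $\mu$.
\item\label{it:cover} For almost every $g$, we have $\Lambda\subset\bigcup_{w\in W}B(wg)$.
\item\label{it:sep} There is $\epsilon_0>0$ such that $\phi(g)$ is $\epsilon_0$-separated for $\dd$, for almost every $g$.
\item\label{it:disj} If $w\in W\sm Q$, then $\phi(g)\cap B(wg)=\emptyset$ for almost every $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{it:ae} Let $p[g,x]$ be the measure of $\{k\in K:x\in B(kg)\}$. Since basins are open, $p$ is lower semicontinuous on $\Lambda^\alpha$. Whether $p[g,x]>0$ depends only on $x$, and the set of such $x$ is open and $\Gamma$-invariant. It is nonempty, because almost every $B(g)$ meets a fixed countable dense subset of $\Lambda$. By minimality, $p$ is positive, and so it is bounded below over compact subsets of $\Omega$. By \ref{F:RW} and \ref{F:EM}, the bounded martingale $p[h_j\cdots h_1g,x]$ tends to $1$. Hence $p=1$.

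\eqref{it:unique} By \eqref{it:ae}, for every $[g,x]\in\Lambda^\alpha$ we have $x\in B(ug)$ for almost every $u\in N$. So a $P$-invariant probability measure $\mu'$ on $\Lambda^\alpha$ is carried by $\{x\in B(g)\}$. Lemma~\ref{lem:sinks}\eqref{it:rec} gives $\mu'\le k_0\mu$, and ergodicity gives $\mu'=\mu$.

\eqref{it:cover} The compact set $\Lambda\sm\bigcup_wB(wg)$ is unchanged when $g$ is multiplied on the left by $A$. If the claim fails, this set is nonempty for almost every $g$. The measures over $m$ carried by these sets then form a nonempty compact convex set, which contains an ergodic $A$-invariant measure $\mu'$. By Lemma~\ref{lem:dichotomy} and \ref{F:AV}, some $w\mu'$ is $AN$-invariant. Its average over the finite group $P/AN$ is $\mu$, by \eqref{it:unique}. So $x\in\phi(wg)\subset B(wg)$ holds $\mu'$-almost everywhere, a contradiction.

\eqref{it:sep} By \eqref{it:ae}, each point of $\Lambda$ has a neighborhood $O$ such that, for a set of $g$ of positive measure, any two points of $O$ are asymptotic for $\dd_{b^tg}$. This property depends only on $P^-g$, whereas $\phi(g)$ depends only on $Pg$. The map $g\mapsto(P^-g,Pg)$ sends the Haar measure class to the product class. Since the sets $B(g,x)$ are disjoint, $\phi(g)$ has at most one point in $O$ for almost every $g$. Now use compactness of $\Lambda$.

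\eqref{it:disj} The measures $w\mu$ and $\mu$ are distinct and ergodic for the diagonal group, so they are mutually singular. Apply Lemma~\ref{lem:sinks}\eqref{it:rec} to $w\mu$.
\end{proof}

\subsection{A contracting random walk}
Almost every $k\in K$ can be written as $vp$ with $v\in N^-$ and $p\in P$. For $a\in\overline{A^+}$ we then have
\begin{equation}\label{eq:bruhat}
ak=(ava\inv)\,a\,p,
\end{equation}
where $ava\inv$ is bounded independently of $a$, and $p$ preserves $\mu$. Hence $\iint\log\|D_y(b^Tk)\|\,d\mu(y)\,dk<0$ for large $T$. Smoothing the uniform measure on $Kb^TK$ and taking a convolution power, we obtain $\tau$ as in \ref{F:RW} and \ref{F:EM} with
\begin{equation}\label{eq:neg}
\iint\log\|D_yh\|\,d\tau(h)\,d\mu(y)<0.
\end{equation}
The integral is unchanged if $\mu$ is replaced by its $K$-average. Let $h_1,h_2,\dots$ be independent with law $\tau$.

\begin{lemma}\label{lem:LD}
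Let $X$ be a compact metric $\Gamma$-space. Let $f$ be bounded and upper semicontinuous on $\supp\,\tau\times X^\alpha$, with $\iint f\,d\tau\,d\nu<0$ for every stationary probability measure $\nu$. Then there is $\theta\in(0,1)$ such that, for all $y\in X^\alpha$ and $j\geq1$,
\[
\mathbb E\exp\Bigl(\theta\sum_{i<j}f(h_{i+1},h_i\cdots h_1y)\Bigr)\le Ce^{-cj}\Psi(y).
\]
\end{lemma}

\begin{proof}
Put $\tilde f(h,y)=f(h,y)+R\log(\Psi(hy)/\Psi(y))$ and $F(y)=\int\tilde f(h,y)\,d\tau(h)$. For large $R$, we have $F\le-1$ outside a compact set. Stationary probability measures are over $m$, so $F$ has negative integral for each of them.

Consider the averaged distributions of the first $T$ steps of the walk, from arbitrary starting points, as $T\to\infty$. A vague limit $\nu$ is stationary, of some mass $q\le1$. Along the corresponding sequence, the upper limit of the integrals of $F$ is at most $\int F\,d\nu-(1-q)<0$. So for some $T$, the expected sum of $\tilde f$ over $T$ steps is at most $-1$ from every starting point.

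This sum $S$ is bounded. Hence $\mathbb Ee^{\theta S}\le1-\theta+C\theta^2\le e^{-\theta/2}$ for small $\theta\leq 1/R$. Iterate, and use $\Psi\ge1$.
\end{proof}

\begin{proposition}\label{prop:estimates}\
\begin{enumerate}
\item There is $\kappa>0$ such that, for $h$ near $I$,
\begin{equation}\label{eq:holder}
\int_\Omega\dd_g(\phi(g),\phi(hg))\,dm\le C\|h-I\|^\kappa.
\end{equation}
\item\label{it:aj} There are $c,C_1>0$ and $a_j\in A$ with $|a_j|\le C_1j$ such that the following holds for large $j$. For $g\Gamma$ outside a set of measure $e^{-cj}$, we have $\dd_{a_jg}\le e^{-cj}\dd_g$ on the $\dd_g$-ball of radius $e^{-C_1j}$ about each point of $\phi(g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\mathcal S$ be the essential range of $\phi$. By Lemma~\ref{lem:basins}\eqref{it:sep}, it is a compact $\Gamma$-space of $k_0$-point sets. On $(\Lambda\times\mathcal S)^\alpha$ put $\Delta[g,x,S]=\min_{x'\in S}\dd_g(x,x')$. By Lemma~\ref{lem:basins}\eqref{it:unique}, any $P$-invariant probability measure on this space has $x\in\phi(g)=S$ almost everywhere. So stationary probability measures are carried by $\{\Delta=0\}$.

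Define $f(h,y)=\log(\Delta(hy)/\Delta(y))$ where $\Delta>0$, and $f(h,y)=\log\|D_{[g,x]}h\|$ where $\Delta=0$. This function is bounded and upper semicontinuous. By \eqref{eq:neg}, Lemma~\ref{lem:LD} applies. Since $\Delta\le\Delta^\theta\leq 1$, we get
\begin{equation}\label{eq:sync}
\int\dd_{hg}(S,S')\,d\tau^{*j}(h)\le Ce^{-cj}\Psi(g\Gamma)\qquad\text{for all }S,S'\in\mathcal S.
\end{equation}

Put $\Phi(g_1,g_2)=\int_\Omega\dd_g(\phi(g_1g),\phi(g_2g))\,dm$. This is a pseudometric on $P\backslash G$, and $\Phi(g_1h,g_2h)\le e^{L_0|h|}\Phi(g_1,g_2)$. Integrating \eqref{eq:sync} over $\Omega$ gives $\int\Phi(g_1h\inv,g_2h\inv)\,d\tau^{*j}(h)\le Ce^{-cj}$ for all $g_1,g_2$. By the Cartan decomposition, there is $a\in\overline{A^+}$ with $|a|\le Cj$ and
\[
\iint_{K\times K}\Phi(k_1a\inv,k_2a\inv)\,dk_1\,dk_2\le Ce^{-cj}.
\]
Let $\calO_0$ be a fixed bounded neighborhood of $I$ in $N^-$, and put $\calO=a\calO_0a\inv$. Haar measure on $\calO_0\calO_0$ has bounded density in $P\backslash G$. So the mean of $\Phi$ over pairs in $\calO\calO$ is at most $Ce^{-cj}$.

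The set $\calO$ is bounded independently of $j$, and it contains the ball of radius $e^{-Cj}$ in $N^-$. For $v,v_1,v_2\in\calO$,
\[
\Phi(I,v)\le C\Phi(v_1,vv_1)\le C\Phi(v_1,v_2)+C\Phi(v_2,vv_1).
\]
Averaging over $v_1$ and $v_2$ gives $\Phi(I,v)\le Ce^{-cj}$. Every $h$ near $I$ lies in $Pv$ for some $v\in N^-$ with $\|v-I\|\le C\|h-I\|$, so \eqref{eq:holder} follows.

(2) For small $\rho$, Lemma~\ref{lem:LD} applies to $f=\ell^+_\rho$ on $\Lambda^\alpha$. For large $C$, a ball of radius $\rho_j=e^{-Cj}$ has radius less than $\rho$ during $j$ steps of the walk. Therefore
\[
\iint\exp(\theta\ell^+_{\rho_j}(h,y))\,d\tau^{*j}(h)\,d\mu(y)\le Ce^{-cj}.
\]
By bi-$K$-invariance, the integral over $y$ obeys a bound of the same form for some $h=a_jk$. Here $a_j\in\overline{A^+}$, $|a_j|\le Cj$, and $k$ lies in a fixed small neighborhood of $I$ in $K$. Conclude by \eqref{eq:bruhat} and Markov's inequality.
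\end{proof}

\section{Hecke points and a closing lemma for the diagonal group}

\subsection{Many compact orbits of small volume}
Let $m_\delta$ be normalized Haar measure on $\{h\in G:\|h-I\|\le\delta\}$. For a lattice $\Pi\subset A$, write $\Pi^L$ for the subgroup of $L$-th powers.

\begin{proposition}\label{prop:hecke}
There are a lattice $\Pi\subset A$ and, for each small $\delta>0$, an integer $L=\delta^{-o(1)}$ and a finitely supported $\Pi$-invariant probability measure $\sigma$ on $\Omega$ with the following properties. The group $\Pi^L$ fixes every point of $\supp\,\sigma$, and for every Borel set $E\subset\Omega$,
\[
(m_\delta\times\sigma)\{(h,\omega):h\omega\in E\}\le Cm(E)^{1/2},
\]
with $C$ independent of $\delta$.
\end{proposition}

\begin{proof}
The statement passes to commensurable lattices: lift $\sigma$ uniformly to a finite cover, or push it down. This multiplies $L$ by a bounded factor. By the arithmeticity theorem \cite{Ma}, we may thus assume the following.

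There is an adjoint absolutely simple group $\bfH$ over a number field $F$, which is $\PGL(n,\R)$ at one real place $v_0$ and is compact at the other infinite places. The lattice $\Gamma$ is the preimage in $G$ of $\bfH(F)\cap\calK$. Here $\calK=\prod_{v\ne v_0}\calK_v$ is a compact open subgroup of the adelic points away from $v_0$.

The space $\calY=\calK\backslash\bfH(\mathbb A)/\bfH(F)$ is a finite union of $G$-orbits, one of which is $\Omega$. Let $H^+$ be the image in $\bfH(\mathbb A)$ of the adelic points of the simply connected cover. By strong approximation, the $G$-orbits are the fibers of the map from $\calY$ to the finite abelian group $\mathcal C=\bfH(\mathbb A)/\calK H^+\bfH(F)$.

By \cite[Theorem 2.8]{PR}, some point $\omega_0=g\Gamma$ has a compact $A$-orbit. Let $\Pi$ be its stabilizer in $A$. The image of $g\inv\Pi g$ lies in a maximal $F$-torus of $\bfH$. Fix a Galois extension of $\Q$ which contains $F$ and splits this torus. For each large prime $p$ that splits completely in this extension, choose a place $v$ of $F$ over $p$. Then $\bfH(F_v)=\PGL(n,\Q_p)$ and $\calK_v=\PGL(n,\Z_p)$, and $g\inv\Pi g$ is diagonalizable modulo $p$.

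Let $T_p$ be the operator that averages over $\calK_v\backslash\calK_v\,\diag(p,1,\dots,1)\,\calK_v$. These cosets form a projective space over $\mathbb F_p$, so $g\inv\Pi^{p-1}g$ acts trivially on them. The operators $T_p$ commute with $G$ and with each other. By strong approximation, an $\SL(n,\Q_p)$-invariant function on $\bfH(\mathbb A)/\bfH(F)$ is $H^+$-invariant. So \ref{F:Oh} gives $\|T_p\|\le p^{-1/4}$ on the functions in $L^2(\calY)$ with mean zero on each $G$-orbit; compare \cite{COU}.

Let $T$ be the product of the $T_p$ over these primes $p\le x$. We discard at most $|\mathcal C|^2$ of the primes, so that $T$ preserves each $G$-orbit. By Chebotarev's theorem, $T$ has norm at most $e^{-cx}$ on the functions of mean zero on $\Omega$. Let $\sigma$ be the image under $T$ of the Dirac mass at $\omega_0$. The density of $m_\delta*\sigma$ has $L^2$ norm at most $1+Ce^{-cx}\delta^{-\dim G/2}$. This is bounded if $x$ is a large constant multiple of $\log(1/\delta)$, and the Cauchy--Schwarz inequality gives the required estimate.

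The support of $\sigma$ is fixed pointwise by $\Pi^L$, where $L=\operatorname{lcm}\{p-1:p\le x\}$. It remains to show that $\log L=o(x)$. Fix $\eta>0$. The powers of primes $q\le\eta x$ contribute at most $\sqrt x\log x+2\eta x$ to $\log L$. If a prime $q>\eta x$ divides $L$, then $iq+1$ is prime for some $i<1/\eta$. By Brun's sieve \cite{HR}, there are $O_\eta(x/\log^2x)$ such $q\le x$, and they contribute $O_\eta(x/\log x)$.
\end{proof}

\subsection{Closing}
A \emph{sink} is a fixed or periodic point at which the derivative of the return map has spectral radius less than $1$.

\begin{proposition}\label{prop:closing}
There are $g_0\in G$, a lattice $\Pi_1\subset A$ with $\Gamma_1=g_0\inv\Pi_1g_0\subset\Gamma$, and a finite set $\calZ\subset\Lambda$ of fixed points of $\Gamma_1$ such that each $z\in\calZ$ is a sink of some $\gamma_z\in\Gamma_1$, and the basins of these sinks cover $\Lambda$.
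\end{proposition}

\begin{proof}
Take $a_j$ from Proposition~\ref{prop:estimates}. Pass to a subsequence along which $a_j^{1/j}\to b_*$. By Oseledets' theorem, $b_*$ is contracting. For large $j$, put $\rho=e^{-C_1j}$. For $w\in W$, put $\phi_w(g)=\phi(wg)$, and choose $\pi_w\in\Pi$ at bounded distance from $w\inv a_jw$. We define three exceptional subsets of $\Omega$.

First, there is a set $E_1$ with $m(E_1)\le Ce^{-cj}$ outside which, for all $w$, we have $\dd_{\pi_wg}\le\frac1{10}\dd_g$ on the $\rho$-balls about the points of $\phi_w(g)$.

Second, apply Lemmas~\ref{lem:basins}\eqref{it:cover} and~\ref{lem:sinks}\eqref{it:basin}. For almost every $g$ and every $x\in\Lambda$, there are $w$ and $x'\in\phi_w(g)$ with $\dd_{b_*^twg}(x,x')\le C(g)e^{-c't}$ for all $t\geq0$. Fix an integer $i_0>3C_1/c'$. Outside a set $E_2$ whose measure tends to $0$ with $j\to\infty$, every $x\in\Lambda$ is within $\dd_{\pi_w^{i_0}g}$-distance $\rho^2$ of a point of $\phi_w(g)$, for some $w$.

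Third, put $\delta=e^{-C_2j}$, with $C_2$ large. Let $E_3$ be the set where $\int\dd_g(\phi_w(g),\phi_w(hg))\,dm_{\delta^{1/3}}(h)>\rho^2$ for some $w$. By \eqref{eq:holder}, $m(E_3)\le e^{-j}$. Two balls of radius $\delta^{1/3}$ whose centers are at distance $\delta^{1/2}$ overlap in most of their volume. Hence
\begin{equation}\label{eq:lusin}
\dd_g(\phi_w(g),\phi_w(h'g))\le C\rho^2\quad\text{if }\|h'-I\|\le\delta^{1/2}\text{ and }g\Gamma,\ h'g\Gamma\notin E_3.
\end{equation}

Apply Proposition~\ref{prop:hecke}. Each $\Pi$-orbit in $\supp\,\sigma$ has at most $L^d=e^{o(j)}$ points. A union bound gives $g_0\Gamma\in\supp\,\sigma$ and $h$ with $\|h-I\|\le\delta$ such that, for all $\pi\in\Pi$ and $w\in W$,
\[
h\pi g_0\Gamma\notin E_1\cup E_3\cup\pi_w\inv E_3,\qquad hg_0\Gamma\notin E_2\cup\pi_w^{-i_0}E_3.
\]

Fix $w$, and put $S_i=\phi_w(h\pi_w^ig_0)$ and $\dd_i=\dd_{\pi_w^ig_0}$. If $C_2$ is large, the commutators of $h$ with $\pi_w$ and with $\pi_w^{i_0}$ are within $\delta^{1/2}$ of $I$. Since $\phi_w$ is left $A$-invariant, \eqref{eq:lusin} gives
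\[
\dd_{i+1}(S_i,S_{i+1})\le C\rho^2\quad\text{for all }i,\qquad\dd_{i_0}(S_0,S_{i_0})\le C\rho^2.
\]
On the closed $\dd_i$-ball of radius $\rho/2$ about a point of $S_i$, we have $\dd_{i+1}\le\frac14\dd_i$. So this ball lies in the $\dd_{i+1}$-ball of radius $\rho/4$ about a point of $S_{i+1}$.

Put $\gamma_w=g_0\inv\pi_w^Lg_0\in\Gamma$. Then $S_{i+L}=\gamma_w\inv S_i$ and $\dd_{i+L}(x,x')=\dd_i(\gamma_wx,\gamma_wx')$. Consider the closed $\dd_{i_0}$-balls of radius $\rho/2$ about the points of $S_{i_0}$. The element $\gamma_w$ maps each of them, as a contraction, into the interior of one of them. So they are attracted to finitely many periodic sinks of $\gamma_w$. As $w$ varies, these balls cover $\Lambda$, because $hg_0\Gamma\notin E_2$.

Let $\calZ$ be the set of those sinks that lie in $\Lambda$ and have finite orbit under the abelian group $g_0\inv\Pi^Lg_0$. Let $\Gamma_1$ be the finite index subgroup fixing $\calZ$ pointwise. By Poincar\'e recurrence, every $\Gamma_1$-invariant probability measure on $\Lambda$ is carried by the sinks, and hence by $\calZ$. The basins of the points of $\calZ$ are open and $\Gamma_1$-invariant. Their complement in $\Lambda$ is compact and invariant and carries no invariant measure, so it is empty.
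\end{proof}

\section{The stabilizer of the $P$-measure: proof of Theorem~\ref{thm:Q}}

We use $g_0,\Pi_1,\Gamma_1,\calZ$ from Proposition~\ref{prop:closing}. Let $\Sigma_Q^\perp$ be the set of roots whose root spaces are not in the Lie algebra $\mathfrak q$ of $Q$. Let $E_\beta$ be the elementary matrix of a root $\beta$, and put $u_\beta(s)=I+sE_\beta$. Let $V$ be the group of matrices $I+\sum_{\beta\in\Sigma_Q^\perp}v_\beta E_\beta$.

\subsection{The cells of a sequence of points}
Let $x_j\in\Lambda$ and $r_j\to\infty$. For $z\in\calZ$, the functions
\[
F_{z,j}(H)=r_j\inv\log\dd_{\exp(r_jH)g_0}(x_j,z),\qquad H\in\liea,
\]
are nonpositive, and uniformly Lipschitz if $x_j\ne z$. Suppose that they converge to finite functions $F_z$, and put $\calD_z=\{F_z<0\}$.

\begin{lemma}\label{lem:cells}
The closures of the sets $\calD_z$ cover $\liea$. Each nonempty $\calD_z$ is an intersection of at most $d$ open half-spaces.
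\end{lemma}

\begin{proof}
For $\pi\in\Pi_1$ and $\gamma=g_0\inv\pi g_0$, we have $\dd_{\pi g_0}(x,z)=\dd_{g_0}(\gamma x,z)$. Write $g_0\gamma_zg_0\inv=\exp H_z$. Cover $\Lambda$ by compact subsets of the basins, and approximate $\exp(r_jH)$ by elements of $\Pi_1$. This shows that for each $H$ there is $z$ with $F_z(H+tH_z)\le-ct$ for all $t>0$. The first assertion follows. Since $z$ is a sink, we also have
\begin{equation}\label{eq:down}
F_z(H+tH_z)\le F_z(H)-ct\qquad\text{for }H\in\calD_z,\ t\ge0.
\end{equation}

Let $\lambda_1,\dots,\lambda_l\in\liea^*$, $l\le d$, be the distinct Lyapunov functionals of the linear action of $\Pi_1$ on $T_zM$. Take $\pi\in\Pi_1$ at which they have distinct values. By Lemma~\ref{lem:cone}, on each segment in $\calD_z$ parallel to $\log\pi$, the function $F_z$ is convex and piecewise affine, with slopes among the $\lambda_i(\pi)$. These directions are dense. So $F_z$ is convex on every segment in $\calD_z$, and its differential at a point of $\calD_z$, where it exists, is one of the $\lambda_i$.

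Let $H,H'\in\calD_z$. By \eqref{eq:down} and the Lipschitz bound, $[H,H']+tH_z\subset\calD_z$ for large $t$. The set of $t\ge0$ with this property is open. It is also closed, because $F_z\le\max(F_z(H),F_z(H'))<0$ on each such segment. So it contains $0$, and $\calD_z$ is convex.

On $\calD_z$, the convex function $F_z$ is therefore a maximum of at most $d$ affine functions $\lambda_i+c_i$. It vanishes on $\partial\calD_z$. Hence $\calD_z$ is the set where all these affine functions are negative.
\end{proof}

\subsection{Root segments are not collapsed}
Let $\calR$ be the set of $g$ such that $\phi(g)$ is defined and, for each $w\in W\sm Q$, is disjoint from $B(wqg)$ for almost every $q\in Q$. This set is left $Q$-invariant, and it is conull by Lemma~\ref{lem:basins}\eqref{it:disj}. Thus, for every $g\in G$, we have $vg\in\calR$ for almost every $v\in V$.

\begin{lemma}\label{lem:noncollapse}
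Let $z\in\Lambda$ and $\beta\in\Sigma_Q^\perp$. The measure of
\[
\{s\in[-1,1]:u_\beta(s)g\in\calR\text{ and }\phi(u_\beta(s)g)\text{ meets the $\rho$-ball about }z\}
\]
tends to $0$ with $\rho$, uniformly for $g$ in a compact set.
\end{lemma}

\begin{proof}
Write $E_\beta=E_{ij}$ with $i>j$. There is $l$ with $j\le l<i$ and $E_{l+1,l}\notin\mathfrak q$. Let $w\in W\sm Q$ represent the transposition $(l,l+1)$. Consider the real-analytic map
\[
Q^\circ\times\R\to P^-\backslash G,\qquad(q,s)\mapsto P^-wqu_\beta(s).
\]
The sum $\Ad(w)\mathfrak p+\mathfrak p^-$ is the hyperplane of matrices whose $(l,l+1)$ entry vanishes. That entry of $\Ad(wq)E_{ij}$ is $\pm q_{l+1,i}(q\inv)_{j,l}$, which is nonzero for generic $q\in N$. So the map is a submersion somewhere, hence almost everywhere. It sends a smooth probability measure on $Q^\circ$, times Lebesgue measure on $[-1,1]$, to an absolutely continuous measure $\nu$. The right translates $\nu g$, for $g$ in a compact set, are uniformly absolutely continuous.

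Let $\mathcal E_\rho$ be the set of $\eta\in P^-\backslash G$ such that $B(\eta)$ does not contain the $\rho$-ball about $z$. By Lemma~\ref{lem:basins}\eqref{it:ae}, $\mathcal E_\rho$ decreases to a null set. If $s$ belongs to the set in the statement, then $P^-wqu_\beta(s)g\in\mathcal E_\rho$ for almost every $q$. So that set has measure at most $(\nu g)(\mathcal E_\rho)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Q}}
Suppose that $|\Sigma_Q^\perp|>d$. Choose numbers $c_\beta\in[1,3/2]$ so that no $d+1$ of the hyperplanes $\{\beta=c_\beta\}$ have a common point. Put
\[
\calD=\{H\in\liea:\beta(H)<c_\beta\text{ for all }\beta\in\Sigma_Q^\perp\}.
\]
Each $\beta$ defines a facet of $\overline\calD$, since the other roots are at most $3/4$ at the point $c_\beta\beta/\|\beta\|^2$. As $\Sigma_Q^\perp$ spans $\liea^*$, each facet contains a vertex. Each vertex lies on exactly $d$ facets. So $\overline\calD$ has at least two vertices, and hence it has a bounded edge.

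Let $v$ be uniformly distributed in the box $\{v\in V:|v_\beta|\le e^{-rc_\beta}\text{ for all }\beta\}$. Let $H$ lie in the relative interior of the facet of $\beta$, and let $z\in\calZ$. We claim that
\begin{equation}\label{eq:wall}
r\inv\log\min_{x\in\phi(vg_0)}\dd_{\exp(rH)g_0}(x,z)\to0\quad\text{in probability as }r\to\infty.
\end{equation}

Put $a=\exp(rH)$, and write $ag_0=g_r\gamma_r$ with $\gamma_r\in\Gamma_1$ and $g_r$ bounded. The minimum in \eqref{eq:wall} is the $\dd_{g_r}$-distance from $z$ to the nearest point of $\phi(v'g_r)$, where $v'=ava\inv$. Now $v'$ is uniformly distributed in the box
\[
\mathcal B=\{v'\in V:|v'_{\beta'}|\le e^{r(\beta'(H)-c_{\beta'})}\text{ for all }\beta'\}.
\]
These boxes are bounded, and their side in the direction $\beta$ is $[-1,1]$. We have $c_{\beta+\beta'}\le c_\beta+c_{\beta'}$ whenever $\beta+\beta'$ is a root. So $u_\beta(s)\mathcal B$ lies in the doubled box for $|s|\le1$. By Fubini's theorem, the probability of any event for $v'$ is at most a constant times the supremum, over $v''$ in the doubled box, of the measure of the set of $s\in[-1,1]$ for which $u_\beta(s)v''$ lies in the event. Lemma~\ref{lem:noncollapse} now gives \eqref{eq:wall}.

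Apply \eqref{eq:wall} to a countable dense subset of $\partial\calD$ and use a diagonal argument. We obtain $r_j\to\infty$ and $x_j\in\Lambda$ for which all the limits $F_z$ exist and vanish on $\partial\calD$. By Lemma~\ref{lem:cells}, each $\calD_z$ is convex, so it is contained in $\calD$ or disjoint from it. The closures of those contained in $\calD$ cover $\overline\calD$.

One of these closures meets the bounded edge in a nondegenerate segment. This segment is a face of $\overline{\calD_z}$, so $\overline{\calD_z}$ has two vertices. But a polyhedron in $\R^d$ defined by at most $d$ inequalities has at most one vertex. \qed

\section{Continuity of the boundary map: proof of Theorem~\ref{thm:cont}}\label{sec:cont}

Now $Q$ is the stabilizer of $\R e_1$. Put
\[
u_s=I+sE_{21},\qquad a_t=\exp\bigl(t\,\diag(n-2,n-2,-2,\dots,-2)\bigr).
\]
Let $U\subset P$ be the unstable horospherical subgroup of $a_1$, let $U_1$ be a box of volume one in $U$, and put $S=\{a_t\}U$. The element $u_s$ commutes with $a_t$ and normalizes $U$. So both $\phi(g)$ and $\phi(u_sg)$ are unchanged when $g$ is multiplied on the left by $S$.

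For $s\ne0$, these two sets are disjoint for almost every $g$. This follows from Lemma~\ref{lem:basins}\eqref{it:disj}, since $u_s\in QwQ$ for a representative $w$ of the transposition $(1,2)$. Let $\widehat\Lambda$ be the part of $\widehat M$ over $\Lambda\times\Lambda$.

\subsection{A neutral direction}

\begin{lemma}\label{lem:neutral}
Every $S$-invariant measure $\nu$ on $\widehat\Lambda^\alpha$ over $m$ has $\int\mathbf c(a_1,\cdot)\,d\nu=0$.
\end{lemma}

\begin{proof}
Off $SM$, the function $\mathbf c(a_1,\cdot)$ is a bounded coboundary, so it has integral zero there. Suppose then that $\nu$ is carried by $SM$. Average $\nu$ over the centralizer of $a_1$ in $P$, which is amenable and normalizes $S$. This does not change the integral, so we may assume that $\nu$ is $P$-invariant.

Then $\nu$ projects to $\mu$ and is carried by the Oseledets lines $E^1,\dots,E^d$ of $\mu$, with exponents $\lambda_1,\dots,\lambda_d$. Suppose that $\nu$ charges $E^i$. By the Mautner phenomenon, its restriction to $E^i$ is $P$-invariant. So the line field $E^i$ is $P$-equivariant.

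The Weyl group $W_Q$ of $Q$ permutes the basis $\lambda_1,\dots,\lambda_d$. It does so transitively, because its space of invariants in $\liea^*$ is a line. Let $\beta$ be a simple root of the Levi factor of $Q$, with coroot $H_\beta$. The reflection in $\beta$ fixes a hyperplane, so it acts on the basis as a transposition. Thus exactly one exponent is negative at $H_\beta$.

If this exponent were $\lambda_i$, then $E^i$ would be the stable space of $\exp H_\beta$. It would then be equivariant under the root group of $-\beta$, as well as under that of $\beta$. The reflection would fix $\lambda_i$, which is absurd. So $\lambda_i(H_\beta)\ge0$ for all such $\beta$. That is, $\lambda_i$ is the unique $W_Q$-dominant exponent $\lambda$. Hence the integral equals $\lambda(a_1)$ for every $\nu$ carried by $SM$.

It remains to show that $\lambda(a_1)=0$. The measure over $m$ which is uniform on $\phi(g)\times\phi(u_sg)$ is $S$-invariant and has integral zero. A limit of these measures as $s\to0$ has integral zero as well. By \eqref{eq:holder}, it gives mass at least $1/k_0$ to $SM$.
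\end{proof}

\begin{lemma}\label{lem:persist}
Uniformly for $y$ in a compact subset of $\widehat\Lambda^\alpha$,
\[
\int_{U_1}|\mathbf c(a_t,uy)|\,du=o(t)\qquad\text{as }t\to\infty.
\]
\end{lemma}

\begin{proof}
Take $y_j$ in the compact set and $t_j\to\infty$. Consider the distribution of $a_tuy_j$, where $u\in U_1$ and $t\in[0,t_j]$ are uniformly distributed. By \ref{F:KM}, a subsequence converges to an $S$-invariant measure $\nu$ over $m$.

Let $\bar{\mathbf c}=\lim_{T\to\infty}\mathbf c(a_T,\cdot)/T$. This function is $S$-invariant, by the Mautner phenomenon. The restrictions of $\nu$ to $\{\bar{\mathbf c}>0\}$ and to $\{\bar{\mathbf c}<0\}$ project to multiples of $m$, by ergodicity. So Lemma~\ref{lem:neutral} gives $\bar{\mathbf c}=0$ almost everywhere. By subadditivity, for every $T$,
\[
\limsup_j\frac1{t_j}\int_{U_1}|\mathbf c(a_{t_j},uy_j)|\,du\le\frac1T\int|\mathbf c(a_T,\cdot)|\,d\nu.
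\]
The right side tends to $0$ as $T\to\infty$.
\end{proof}

\subsection{Concentration of distances}
Put $b_t=\exp(\frac tn\diag(n-1,-1,\dots,-1))$. All exponents of $\mu$ take the same value $-\chi$ at $b_1$. We have $\chi>0$, since the $W_Q$-average of $\log b$ is a positive multiple of $\log b_1$.

For $0<s<1$, let $D_s(g\Gamma)$ be either the Hausdorff distance or the least distance between $\phi(g)$ and $\phi(u_sg)$, in the metric $\dd_g$. The arguments below apply to both choices. Put $\Xi_s=\log D_s/\log s$.

\begin{proposition}\label{prop:conc}
For every compact $\Omega_0\subset\Omega$, every $\epsilon>0$ and every $q<\infty$,
\[
m\{\omega\in\Omega_0:|\Xi_s(\omega)-\chi|>3\epsilon\}=O(s^q)\qquad\text{as }s\to0.
\]
\end{proposition}

\begin{proof}
If $s=e^{-t}$, then $u_sb_t=b_tu_1$. So $D_s(b_tg\Gamma)$ is computed from the $\dd_{b_tg}$-distances between $\phi(g)$ and $\phi(u_1g)$. By Lemma~\ref{lem:sinks}, these sets are matched in pairs at distance $e^{-\chi t+o(t)}$, while the other distances are bounded below in probability. Therefore $\Xi_s\to\chi$ in measure.

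Choose a Lipschitz function $\varphi\colon\R\to[0,1]$ which is $0$ on $[-2,2]$ and $1$ outside $[-3,3]$. Choose a smooth compactly supported $\zeta\colon\Omega\to[0,1]$ which is $1$ on $\Omega_0$. Put
\[
f_1=\zeta\cdot\varphi\bigl((\Xi_s-\chi)/\epsilon\bigr),\qquad f_2=\varphi\bigl(3(\Xi_s-\chi)/\epsilon\bigr).
\]
Then $\int f_2\,dm\le1/4$ for small $s$. The factors involving $\varphi$ are Lipschitz functions of $D_s$, with constant at most $s^{-C}$. So \eqref{eq:holder} gives $\|f_i\circ h-f_i\|_2\le s^{-C}\|h-I\|^{\kappa/2}$ for small $s$.

Fix a large $R$, and put $t=R\log(1/s)$. Apply Lemma~\ref{lem:persist} to the $k_0^2$ pairs in $\phi(g)\times\phi(u_sg)$. For small $s$ and almost every $\omega\in\supp\,\zeta$, at least half of the $u\in U_1$ satisfy $|\Xi_s(a_tu\omega)-\Xi_s(\omega)|\le\epsilon$. If $f_1(\omega)>0$, then $f_2(a_tu\omega)=1$ for these $u$. By \ref{F:KM},
\[
\frac12\int f_1\,dm\le\int_{U_1}\int f_1(\omega)f_2(a_tu\omega)\,dm\,du\le\frac14\int f_1\,dm+Cs^{cR-C}.
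\]
The constants $c$ and $C$ do not depend on $R$, and $R$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cont}}
Apply Proposition~\ref{prop:conc} to the Hausdorff distance. For $\theta<\chi$, $q<\infty$ and compact $G_0\subset G$, we get
\[
\bigl\|\dd(\phi(hg),\phi(g))\bigr\|_{L^q(G_0)}\le C\|h-I\|^\theta
\]
when $h=u_s$. Conjugating by $W\cap Q$ gives the same bound for $h=I+sE_{i1}$. By $Q$-invariance of $\phi$, it then holds for all $h$ near $I$.

If $\chi>1$, this bound makes $\phi$ essentially constant, which it is not. So $\chi\le1$. Apply the local embedding $B^\theta_{q,\infty}\subset C^{\theta-\dim G/q}$ to the functions $g\mapsto\min_{x\in\phi(g)}\dd(z,x)$, for $z$ in a countable dense subset of $M$. The bounds are uniform in $z$. Hence $\phi$ has a version which is locally $\theta$-H\"older for every $\theta<\chi$.

Regard $\phi$ as a function of $\xi=g\inv\R e_1\in\RP^d$. Then $\phi(\gamma\xi)=\gamma\phi(\xi)$. By Lemma~\ref{lem:basins}\eqref{it:sep}, the set
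\[
Y=\{(\xi,x):x\in\phi(\xi)\}
\]
is a $k_0$-sheeted cover of $\RP^d$.

Next apply Proposition~\ref{prop:conc} to the least distance. Suppose that $D_s(g\Gamma)\le s^{\chi+4\epsilon}$ for some $g\in K$. By H\"older continuity, $D_s<s^{\chi+3\epsilon}$ on a ball of radius $s^C$ about $g\Gamma$. This is impossible for small $s$. Thus, for every $\epsilon>0$ and all sufficiently close $\xi,\xi'$,
\begin{equation}\label{eq:lower}
\dd(x,x')\ge c\operatorname{dist}(\xi,\xi')^{\chi+\epsilon}\qquad\text{for }x\in\phi(\xi),\ x'\in\phi(\xi').
\end{equation}

The group $\Gamma$ acts proximally on $\RP^d$, so any two distinct points can be moved close together. Hence \eqref{eq:lower} shows that the projection $Y\to M$ is injective. By invariance of domain and connectedness of $M$, it is a homeomorphism. In particular, $\Lambda=M$.

By \eqref{eq:lower}, the resulting covering map $M\to\RP^d$ is H\"older with every exponent less than $1/\chi$. It is not constant, so $\chi\ge1$. Therefore $\chi=1$. \qed

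\section{Small-scale structure of the conjugacy: proof of Theorem~\ref{thm:linear}}

Put $f=\psi\inv\colon Y\to M$. Say that $f$ is \emph{asymptotically linear} on an open set $O$ if there is a continuous family of linear isomorphisms $\Theta_\xi$, $\xi\in O$, with the following property in charts. Whenever $\xi_j\to\xi\in O$ and $s_j\downarrow0$, there are $t_j\ne0$ such that
\begin{equation}\label{eq:AL}
t_j\inv\bigl(f(\xi_j+s_jy)-f(\xi_j)\bigr)\to\Theta_\xi y\qquad\text{locally uniformly in }y\in\R^d.
\end{equation}
This property is preserved by composition with $C^1$ diffeomorphisms on either side. We will prove it on one nonempty open set. By minimality, it then holds near every point.

\subsection{Pencils of lines}
Let $\Gamma_1\subset\Gamma$ be conjugate in $G$ to a lattice in $A$, with trivial sign character. In a suitable affine chart $\R^d\subset Y$, it acts by matrices $\diag(e^{\beta_1(\gamma)},\dots,e^{\beta_d(\gamma)})$, and $(\beta_1,\dots,\beta_d)$ embeds it as a lattice in $\R^d$. If all $\beta_i(\gamma)$ are negative, the H\"older bounds give
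\begin{equation}\label{eq:rates}
\lim_{t\to\infty}\frac1t\log\dd(\gamma^tf(y),\gamma^tf(y'))=\max\{\beta_i(\gamma):y_i\ne y_i'\}\qquad(y\ne y').
\end{equation}
Suppose also that the $\beta_i(\gamma)$ are distinct. By Lemma~\ref{lem:cone}, they are then exactly the logarithms of the moduli of the eigenvalues of $D_{f(0)}\gamma$.

Fix $i$. Let $E_i(y)$ be the set of limits of the secant lines through $f(y')$ and $f(y'')$, as $y',y''\to y$ with $y'-y''\in\R e_i$. These sets are nonempty and $\Gamma_1$-equivariant, and they have closed graph.

Choose $\gamma$ as above with $\beta_i(\gamma)$ the smallest. By \eqref{eq:rates}, the secants near $f(0)$ have index $1$ in Lemma~\ref{lem:cone}. So they tend to the strongest eigenline as $y',y''\to0$. Consequently, each line in $E_i(y)$ is contracted by $\gamma$ at the rate $\beta_i(\gamma)$. No plane is contracted at this rate, since every plane contains a vector of index greater than $1$. Hence $E_i(y)$ is a single line, which depends continuously on $y$. In particular, $f$ maps lines parallel to $e_i$ to $C^1$ curves tangent to $E_i$.

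By \eqref{eq:rates}, every $\gamma\in\Gamma_1$ multiplies lengths in $E_i(0)$ by $e^{\beta_i(\gamma)}$. So $E_1,\dots,E_d$ are independent at $0$, and hence everywhere. Moreover, any $\gamma$ with all $\beta_j(\gamma)<0$ contracts $E_i$ at the rate $\beta_i(\gamma)$, locally uniformly.

The lines parallel to $e_1$ form a pencil with center at infinity. Translate this pencil by an element of $\Gamma$ that moves the center off the hyperplane at infinity. On a nonempty open subset of $\R^d$, the lines of the new pencil have directions with no zero coordinate, and the secants of their images converge to a continuous line field $E_0$.

Suppose that $E_0\subset\bigoplus_{j\ne i,\,j\geq1}E_j$ on some open set. Choose $\gamma$ with $\beta_i(\gamma)$ negative and strictly the largest. The image of a short segment of the new pencil then shrinks in length at a rate smaller than $\beta_i(\gamma)$, contrary to \eqref{eq:rates}. So there is a nonempty open set $O$ on which any $d$ of the lines $E_0,\dots,E_d$ are independent.

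\subsection{Proof of \eqref{eq:AL} on $O$}
Let $\Theta_\xi$ be a linear isomorphism taking the directions of the $d+1$ pencils at $\xi$ to $E_0(\xi),\dots,E_d(\xi)$. It is unique up to a scalar, and it can be chosen continuously after shrinking $O$. Put $f_j(y)=\Theta_\xi\inv(f(\xi_j+s_jy)-f(\xi_j))$. Rescale the axes so that the new pencil has direction $\mathbf 1=(1,\dots,1)$ at $\xi$. All estimates below are uniform on bounded sets as $j\to\infty$.

The increment of $f_j$ along a positively oriented segment $J$ parallel to $e_i$ has the form $\lambda(J)(e_i+o(1))$, where $\lambda(J)\neq0$ is its $i$-th coordinate. On each such line, $\lambda$ is additive and has constant sign.

Call a coordinate box a \emph{near-cube} if its main diagonal lies on a line of the new pencil. Its edges have equal lengths up to a factor $1+o(1)$. The increment of $f_j$ along the diagonal has direction $\mathbf 1+o(1)$, and it is the sum of the increments along any monotone edge path. So $\lambda$ takes the same value on all edges of a near-cube, up to a factor $1+o(1)$.

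Let $J=[y,y']$ be parallel to $e_i$. Take the near-cube with initial vertex $y$ and edge $J$. Since $d\ge2$, it has an edge at $y'$ in another direction. Take the near-cube with initial vertex $y'$ which shares that edge. We see that $J$ is followed on its line by a segment $J'$ with $|J'|/|J|\to1$ and $\lambda(J')/\lambda(J)\to1$.

Iterate this a bounded number of times, starting from short segments, and use additivity and constancy of sign. It follows that the slopes $\lambda(J)/|J|$ are asymptotically equal for all segments of one line whose lengths are bounded below. Near-cubes show that the slopes of two intersecting coordinate lines are asymptotically equal too. Hence there are $t_j$ with $\lambda(J)=t_j(|J|+o(1))$ for all coordinate segments. Summing along coordinate paths gives $f_j/t_j\to\mathrm{id}$, which is \eqref{eq:AL}.

\subsection{Conclusion}
By \eqref{eq:AL}, the metric dilatation of $f$ at $\xi$ equals that of $\Theta_\xi$. It is bounded by compactness. So $f$, and hence $\psi$, is quasiconformal.

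Embed $M$ smoothly in a Euclidean space. Convolve $f$ with a smooth radial kernel on $Y$ at scale $s$, and retract the result to $M$. This gives smooth maps $f^s\colon Y\to M$ converging uniformly to $f$. If $\xi_j\to\xi$ and $s_j\to0$, then the rescalings of $f^{s_j}$ used in \eqref{eq:AL} converge to $\Theta_\xi$ locally in $C^1$. So $f^s$ is a local diffeomorphism for small $s$. It is a covering map homotopic to a homeomorphism, and hence a diffeomorphism.

Let $\gamma\in\Gamma$. At the points $\alpha_0(\gamma)\xi_j$, with the same $s_j$ and $t_j$, the limit in \eqref{eq:AL} is $D\alpha(\gamma)\circ\Theta_\xi\circ D_\xi\alpha_0(\gamma)\inv$. So the derivative of $(f^{s_j})\inv\circ\alpha(\gamma)\circ f^{s_j}$ at $\xi_j$ converges to $D_\xi\alpha_0(\gamma)$. The sequences were arbitrary, so the maps $\psi_j=(f^{1/j})\inv$, for large $j$, have the required properties. \qed

\appendix

\section{Proof of Proposition~\ref{prop:example}}

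Replace $\Gamma$ by its image in $\PGL(n,\R)$. Fix a finite symmetric generating set $\mathcal F$, with word length $\ell$. Fix a point $\xi\in\RP^d$ with trivial stabilizer and an affine chart centered at $\xi$.

We first construct a smooth diffeomorphism $f$, arbitrarily $C^0$ close to the identity, such that $f(\xi)=\xi$, $D_\xi f=e\cdot\mathrm{Id}$, and $f\gamma f\inv$ is arbitrarily $C^1$ close to $\gamma$ for all $\gamma\in\mathcal F$.

Given $\eta>0$, choose a smooth $\varphi\colon\R\to[0,1]$ with $|\varphi'|\le\eta$ which is $1$ near $-\infty$ and $0$ on $[\log\eta,\infty)$. Let $H_t$ be the flow of the vector field $y\mapsto\varphi(\log\|y\|)y$. For $|t|\le1$, we have $D_yH_t=e^{t'}\mathrm{Id}+O(\eta)$ for some $t'=t'(y)$ with $|t'|\le|t|$. Put $w(\gamma)=\max(0,1-\ell(\gamma)/R)$. If $\eta$ is small in terms of $R$, the translates of the $\eta$-ball by elements of length at most $R+1$ are disjoint. Define
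\[
f=\prod_{\gamma}\gamma H_{w(\gamma)}\gamma\inv.
\]
For $\gamma_0\in\mathcal F$,
\[
f\gamma_0f\inv\gamma_0\inv=\prod_\gamma\gamma H_{w(\gamma)-w(\gamma_0\inv\gamma)}\gamma\inv.
\]
Scalars commute with all derivatives, so this map is within $O(1/R)+O_R(\eta)$ of the identity in $C^1$. Take $R$ large and then $\eta$ small.

Choose such maps $f_1,f_2,\dots$ inductively, and put $F_j=f_1\circ\dots\circ f_j$. Since $D_\xi F_j=e^j\mathrm{Id}$, there is $y_j\ne0$ with $\|F_j(y_j)\|>2^j\|y_j\|$ and $F_j(y_j)$ in the unit ball. Choose each later map so close to the identity, in the senses above, that three conditions hold. The $F_j$ converge to a homeomorphism $F$. The strict inequalities at the $y_j$ persist for $F$. The maps $F_j\gamma F_j\inv$ converge in $C^1$ for all $\gamma\in\mathcal F$.

Then $\gamma\mapsto F\gamma F\inv$ is a $C^1$ action, and $F$ is not Lipschitz. A homeomorphism commuting with the standard action fixes the attracting fixed points of all proximal elements, and these points are dense. So $F$ is the only conjugacy. \qed

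\end{document}
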